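\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\md}{\mathrm d}
\newcommand{\vd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Os}{O_*}
\newcommand{\Gb}{\bar\Gamma}
\newcommand{\Gt}{\tilde G}
\newcommand{\Cv}{\mathcal C}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title{The dynamical $\Phi^4_3$ model with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

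\begin{document}

\begin{abstract}
We construct the dynamical $\Phi^4_3$ model advected by an incompressible velocity field that is white in time and H\"older continuous in space, with any positive exponent. The solution is global and comes down from infinity. For exponents above $1/2$, including Kraichnan's ensemble with Kolmogorov scaling, the counterterms are the same constants as without advection.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the singular stochastic PDE
\begin{equation}\label{chief}
\md\phi+\sigma_k\cdot\nabla\phi\circ\md w^k=(\Delta\phi-\phi^3)\vd t+\md W
\end{equation}
on $(0,\infty)\times\T^3$, where $\T^3=\R^3/\Z^3$. Here $W$ is a cylindrical Wiener process on $L^2(\T^3)$ and $w^1,w^2,\dots$ are standard Wiener processes. They are all independent and two-sided. The symbol $\circ$ denotes Stratonovich integration, and we sum over $k$. The deterministic vector fields $\sigma_k$ satisfy, for some $\alpha\in(0,1]$ and $\Lambda<\infty$,
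\begin{equation}\label{hyp}
\dv\sigma_k=0,\qquad \sum_k|\sigma_k(x)|^2\le\Lambda^2,\qquad
\sum_k|\sigma_k(x)-\sigma_k(y)|^2\le\Lambda^2|x-y|^{2\alpha}.
\end{equation}
The main example is Kraichnan's model of turbulence \cite{Kr}, in which Kolmogorov scaling corresponds to $\alpha=2/3$. Equation \eqref{chief} is then ``model A'' of critical dynamics under turbulent mixing. Such models have been studied in physics by the perturbative renormalisation group \cite{AHH,AK}.

For $\sigma=0$, local solutions were constructed by Hairer \cite{Ha}, and by other methods in \cite{CC,Kup,Du}. Global bounds were proved in \cite{MW,MoW,JP}. There is also a well developed theory of transport noise for equations with function-valued solutions; see \cite{Kry,AV}. Neither theory covers \eqref{chief}. Its solution is a distribution, and its cube must be renormalised. At the same time $\dot w^k$ has parabolic regularity just below $-1$, so the transport term is as singular as $\Delta\phi$. Thus \eqref{chief} is not subcritical in the sense of \cite{Ha}.

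We prove that the renormalised equation nevertheless has a global continuum limit, for every $\alpha>0$ and every $\Lambda$. The statement requires a regularisation of both noises.

\begin{definition}
A family $(\sigma^\eps)_{0<\eps\le1}$ is \emph{admissible} if each $\sigma^\eps$ consists of finitely many smooth fields satisfying \eqref{hyp}, and $\sup_x\sum_k|\sigma_k^\eps(x)-\sigma_k(x)|^2\to0$ as $\eps\to0$.
\end{definition}

Mollification and truncation give such a family. No rate of convergence is required. Put $P_\eps=e^{\eps^2\Delta}$, and let $\phi^\eps$ solve
\begin{equation}\label{reg}
\md\phi^\eps+\sigma^\eps_k\cdot\nabla\phi^\eps\circ\md w^k
=\bigl(\Delta\phi^\eps-(\phi^\eps)^3+m_\eps\phi^\eps\bigr)\vd t+P_\eps\vd W,\qquad \phi^\eps(0)=\phi_0 .
\end{equation}
Let $X^\eps$ solve the same equation without the terms $-(\phi^\eps)^3+m_\eps\phi^\eps$, starting from zero at time $-1$. Set $A_\eps(t,x)=\E[X^\eps(t,x)^2\mid w]$. With $\Gamma_t$ the heat kernel on $\R^3$, define
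\[
c_\eps(r,x)=\int_0^\infty\Gamma_{r+2u+2\eps^2}(x)\vd u,\qquad a_\eps=c_\eps(0,0),\qquad
b_\eps=2\int_0^1\!\!\int_{\R^3}\Gamma_r(x)c_\eps(r,x)^2\vd x\vd r .
\]
These are the usual renormalisation constants for $\sigma=0$. They are of order $1/\eps$ and $\log(1/\eps)$.

\begin{theorem}\label{main}
Assume \eqref{hyp}, let $(\sigma^\eps)$ be admissible, and let $\phi_0\in C(\T^3)$. Suppose that either
\begin{enumerate}
\item[(i)] $\alpha>1/2$ and $m_\eps=3a_\eps-9b_\eps$; or
\item[(ii)] $\alpha>0$ and $m_\eps=3A_\eps(t,x)-9b_\eps$.
\end{enumerate}
Then there is a process $\phi$, which does not depend on the admissible family, such that
\[
\lim_{\eps\to0}\E\sup_{t_0\le t\le T}\|\phi^\eps(t)-\phi(t)\|^p_{C^{-\nu}(\T^3)}=0
\]
for all $0<t_0<T<\infty$, $\nu>1/2$ and $1\le p<\infty$.
\end{theorem}

In case (i) the counterterm does not involve $\sigma$. In particular it does not see the eddy diffusivity $\frac12\sigma_k\otimes\sigma_k$ that appears in the It\^o form of \eqref{reg}. In case (ii) the cube is Wick ordered given the velocity field, so the first counterterm is random. We do not decide whether a deterministic counterterm suffices for $\alpha\le1/2$.

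The convergence on arbitrary time intervals rests on an a priori estimate that is uniform in the initial datum.

\begin{theorem}\label{apriori}
In either case of Theorem \ref{main}, for each $T$ there are random variables $K_\eps\ge1$, not depending on $\phi_0$, such that $\sup_\eps\E K_\eps^p<\infty$ for all $p<\infty$ and
\[
\|\phi^\eps(t)-X^\eps(t)\|_{L^\infty}\le C\bigl(t^{-1/2}+K_\eps^9\bigr),\qquad 0<t\le T .
\]
The constant $C$ is absolute.
\end{theorem}

The closest earlier results concern variable coefficients. Singh \cite{Si} solved $\Phi^4_3$ in that setting, and Broux, Singh and Steele \cite{BSS} treated the full subcritical regime. Both works assume coefficients that are sufficiently regular in space and time. Clozeau and Singh \cite{CS} allowed random coefficients correlated with the noise, in two dimensions. For smooth $\sigma$, a stochastic flow removes the transport term from \eqref{chief}, but the resulting coefficients are only H\"older continuous in time, with exponent below $1/2$. Under \eqref{hyp} a flow of diffeomorphisms need not exist. To our knowledge, Theorem \ref{main} is new even for smooth non-constant $\sigma$.

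We keep the transport term in the linear propagator and estimate its kernel in $L^p(\Omega)$. Section \ref{s2} compares this kernel with a randomly shifted Gaussian. It uses the dyadic perturbation argument of Wang \cite{Wa}, in the form with energy estimates and moments due to Du and Liu \cite{DL}. Incompressibility cancels the first-order error in the variance, and this gives the constants of case (i) in Section \ref{s3}. The kernel is too rough for the usual Taylor expansions in space-time. Instead we subtract $X^\eps$, as in \cite{DPD}, and expand the solution map over short time intervals (Section \ref{s4}). The expansions are joined in Section \ref{s5} by the sewing method of Davie \cite{Da} and Bailleul \cite{Ba}; see \cite{GT} for sewing with a semigroup. Expansions of effective equations also underlie \cite{Kup,Du}, and the use of a maximum principle at a scale set by the solution is as in \cite{MoW}.

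\section{Kernel estimates}\label{s2}

Fix an integer $T\ge1$. All times lie in a bounded interval determined by $T$. Constants may depend on $\alpha,\Lambda,T$ and on the exponents in a statement, but not on $\eps$ or on space-time points. We usually omit $\eps$. For $z=(t,x)$ put $\|z\|=|t|^{1/2}+|x|$, with the geodesic distance on $\T^3$.

For a random element $Z=Z^\eps$ of a normed space, $Z=O(R)$ means that $\|Z\|_{L^p(\Omega)}\le C_pR$ for every $p<\infty$. We write $Z=\Os(R)$ if, in addition, $Z^\eps$ is Cauchy in every $L^p(\Omega)$ as $\eps\to0$, for fixed values of the other variables. If $Z$ depends on two cut-offs, they tend to zero independently. Both kinds of bounds can be multiplied and integrated, by the H\"older and Minkowski inequalities and dominated convergence. Finally,
\[
\Gb_u(x)=u^{-3/2}e^{-c|x|^2/u}\,1_{u>0},
\]
where $c>0$ may depend on $p$ and may change between occurrences.

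Consider the linear equation with the smooth fields $\sigma=\sigma^\eps$,
\begin{equation}\label{lin}
\md u+\sigma_k\cdot\nabla u\circ\md w^k=\Delta u\vd t .
\end{equation}
These fields generate a stochastic flow of volume preserving diffeomorphisms \cite{Ku}. Composition with the flow turns \eqref{lin} into a parabolic equation in divergence form, with coefficients smooth in $x$ and continuous in $t$. Hence \eqref{lin} has a pathwise propagator $S_{t,s}$. The same change of variables gives \eqref{reg} a unique global continuous solution. Let $\Gt(t,x;s,y)$ be the kernel of $S_{t,s}$ on $\R^3$, and let $G$ be its periodisation. Both are set to zero for $t\le s$. We use four standard properties.
\begin{enumerate}
\item[(P1)] The kernels are non-negative and continuous for $s<t$, and have integral one in each space variable. The operator $S_{t,s}$ depends only on the increments of $w$ in $[s,t]$, and $S_{t,r}S_{r,s}=S_{t,s}$.
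\item[(P2)] For fixed $t$, the function $(r,y)\mapsto\Gt(t,x;t-r,y)$ is the fundamental solution, with pole $(0,x)$, of \eqref{lin} driven by $r\mapsto w_{t-r}-w_t$.
\item[(P3)] Solutions of \eqref{lin} and of its adjoint satisfy $\md\|u\|_2^2=-2\|\nabla u\|_2^2\vd t$. By Nash's argument \cite{Na}, $\Gt,G\le C(t-s)^{-3/2}$ pathwise.
\item[(P4)] The mean $\E\Gt$ is the heat kernel of $\Delta+\frac12\dv(\sigma_k\otimes\sigma_k\nabla)$. By Aronson's theorem \cite{Ar}, $\E\Gt\le C\Gb_{t-s}(x-y)$.
\end{enumerate}
Since $\E\Gt^p\le(C(t-s)^{-3/2})^{p-1}\E\Gt$, it follows that
\begin{equation}\label{gauss}
\Gt(t,x;s,y),\ G(t,x;s,y)=O\bigl(\Gb_{t-s}(x-y)\bigr).
\end{equation}

Let $\sigma'$ be another finite set of smooth fields satisfying \eqref{hyp}. Put $\eta=\sigma-\sigma'$, $|\eta|^2=\sum_k|\eta_k|^2$, and $\Theta=\eta_k\otimes\sigma'_k-\sigma'_k\otimes\eta_k$. Suppose that $u$ solves \eqref{lin} on $\R^3$ and that $\md u'+\sigma'_k\cdot\nabla u'\circ\md w^k=\pm\Delta u'\vd t$. It\^o's formula and integration by parts give
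\begin{equation}\label{ito}
\begin{split}
\md\la u,u'\ra={}&-(1\pm1)\la\nabla u,\nabla u'\ra\vd t
+\tfrac12\la\nabla u,(\Theta-\eta_k\otimes\eta_k)\nabla u'\ra\vd t\\
&+\la u,\eta_k\cdot\nabla u'\ra\vd w^k .
\end{split}
\end{equation}
Take the plus sign and put $v=u-u'$. As $\Theta$ is antisymmetric and $\dv\eta_k=0$,
\[
\md\|v\|_2^2+2\|\nabla v\|_2^2\vd t
=\Bigl(\sum_k\|\eta_k\cdot\nabla u'\|_2^2-\la\nabla v,(\Theta-\eta_k\otimes\eta_k)\nabla u'\ra\Bigr)\md t
-2\la v,\eta_k\cdot\nabla u'\ra\vd w^k .
\]
We have $|\Theta|+|\eta|^2\le C|\eta|$. The Young and Burkholder--Davis--Gundy inequalities therefore yield, for $p\ge2$,
\begin{equation}\label{energy}
\Bigl\|\,\|v_t\|_2+\Bigl(\int_s^t\|\nabla v\|_2^2\Bigr)^{1/2}\Bigr\|_{L^p(\Omega)}
\le C\Bigl\|\,\|v_s\|_2+\Bigl(\int_s^t\bigl\||\eta|\nabla u'\bigr\|_2^2\Bigr)^{1/2}\Bigr\|_{L^p(\Omega)} .
\end{equation}

\begin{lemma}\label{freeze}
Fix $x\in\R^3$ and $0<\gamma<\alpha/2$. Put $\beta_t=\sigma_k(x)w^k_t$ and
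\[
\theta_t=\Gt(t,\cdot\,;0,x),\qquad \pi_t=\Gamma_t(\cdot-x-\beta_t),\qquad v=\theta-\pi .
\]
Then
\begin{equation}\label{first}
\|v_t\|_1=O(t^\gamma),\qquad
\|v_t\|_2+\Bigl(\int_t^{2t}\|\nabla v\|_2^2\Bigr)^{1/2}=O(t^{\gamma-3/4}).
\end{equation}
If moreover $\gamma>1/4$, then
\begin{equation}\label{second}
\|P_\eps\theta_t\|_2^2-\|\Gamma_{t+\eps^2}\|_2^2=O(t^{2\gamma-3/2}).
\end{equation}
\end{lemma}

\begin{proof}
The function $\pi$ solves \eqref{lin} with the constant fields $\sigma'=\sigma(x)$. For this choice, $|\eta(y)|\le\Lambda(|y-x-\beta_r|^\alpha+|\beta_r|^\alpha)$. Hence
\begin{equation}\label{etapi}
\bigl\||\eta|\nabla\pi_r\bigr\|_2=O(r^{\alpha/2-5/4}),\qquad
\bigl\||\eta|^2\nabla\pi_r\bigr\|_1=O(r^{\alpha-1/2}).
\end{equation}
Let $t_j=2^{-j}t$ and $e_j=S_{t_j,t_{j+1}}\pi_{t_{j+1}}-\pi_{t_j}$.

\begin{claim}
$\|e_j\|_2=O(t_j^{\alpha/2-3/4})$ and $\|e_j\|_1=O(t_j^\gamma)$.
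\end{claim}

The first bound follows from \eqref{energy} and \eqref{etapi}. The function $e_j$ is a difference of two probability densities. By (P1) and (P4), their means are at most $C\Gb_{t_j}(\cdot-x)$. So the integral of $|e_j|$ outside the ball with centre $x$ and radius $R\sqrt{t_j}$ is at most $2$ and has mean at most $Ce^{-cR^2}$. Using Cauchy--Schwarz inside the ball, we obtain
\[
\|e_j\|_1=O\bigl(R^{3/2}t_j^{\alpha/2}+e^{-cR^2}\bigr).
\]
The claim follows on taking $R=t_j^{-\kappa}$ with $\kappa>0$ small.

For fixed $\eps$, continuity of the kernel gives $S_{t,t_j}\pi_{t_j}\to\theta_t$ pointwise. Thus $v_t=\sum_{j\ge0}S_{t,t_j}e_j$. Each $S_{t,t_j}$ is a contraction on $L^1$. For $j\ge1$ it maps $L^1$ to $L^2$ with norm at most $Ct^{-3/4}$, by (P3). Summation gives the bounds on $\|v_t\|_1$ and $\|v_t\|_2$. Applying \eqref{energy} on $[t,2t]$ completes the proof of \eqref{first}.

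Now let $\gamma>1/4$. The left side of \eqref{second} equals $2\la v_t,P_\eps^2\pi_t\ra+\|P_\eps v_t\|_2^2$. It remains to prove the following.

\begin{claim}
$\la v_t,P_\eps^2\pi_t\ra=O(t^{2\gamma-3/2})$.
\end{claim}

For $0\le r\le t$ put $\chi_r=\Gamma_{2t+2\eps^2-r}(\cdot-x-\beta_r)$. Then $\chi_t=P_\eps^2\pi_t$, the pairing $\la\pi_r,\chi_r\ra$ is constant in $r$, and \eqref{ito} applies to $(\theta,\chi)$ with the minus sign.

The functions $\pi_r$ and $\chi_r$ are radial about the same point. Their gradients are parallel, so $\nabla\pi\cdot\Theta\nabla\chi=0$. Also $\pi\nabla\chi$ is a gradient, so $\la\pi,\eta_k\cdot\nabla\chi\ra=0$. Since $\la v_r,\chi_r\ra\to0$ as $r\to0$, we get
\begin{align*}
\la v_t,\chi_t\ra={}&\frac12\int_0^t\la\nabla v,(\Theta-\eta_k\otimes\eta_k)\nabla\chi\ra\vd r
+\int_0^t\la v,\eta_k\cdot\nabla\chi\ra\vd w^k\\
&-\frac12\int_0^t\la\nabla\pi,(\eta_k\otimes\eta_k)\nabla\chi\ra\vd r .
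\end{align*}
For $r\le t$ we have $\||\eta|\nabla\chi_r\|_2=O(t^{\alpha/2-5/4})$ and $\|\nabla\chi_r\|_\infty\le Ct^{-2}$. Because $\gamma>1/4$, we may sum \eqref{first} over dyadic intervals to find
\[
\int_0^t\|\nabla v\|_2\vd r+\Bigl(\int_0^t\|v\|_2^2\vd r\Bigr)^{1/2}=O(t^{\gamma-1/4}).
\]
The first two integrals are therefore $O(t^{\gamma+\alpha/2-3/2})$. The third is $O(t^{\alpha-3/2})$ by \eqref{etapi}. This proves the claim and the lemma.
\end{proof}

Write $\beta^x_{s,t}=\sigma_k(x)(w^k_t-w^k_s)$. By (P2) and \eqref{first},
\begin{equation}\label{back}
\Gt(t,x;t-u,\cdot)=\Gamma_u(x-\beta^x_{t-u,t}-\cdot)+v,\qquad
\|v\|_1+u^{3/4}\|v\|_2=O(u^{\alpha/4}).
\end{equation}

\begin{lemma}\label{holder}
Let $\delta=\alpha/8$ and $\Gb^\delta_u=u^{-\delta/2}\Gb_u$. For $z=(t,x)$ and $z'=(t',x')$,
\begin{equation}\label{hol}
G(z;s,y)-G(z';s,y)=O\Bigl(\|z-z'\|^\delta\bigl[\Gb^\delta_{t-s}(x-y)+\Gb^\delta_{t'-s}(x'-y)\bigr]\Bigr).
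\end{equation}
In \eqref{gauss} one may replace $O$ by $\Os$. For $s<t_1\le t_2$ and $1<q\le\infty$, the map $t\mapsto S^\eps_{t,s}$ is Cauchy in every $L^p(\Omega)$, for the supremum over $[t_1,t_2]$ of the operator norm from $L^q(\T^3)$ to $C(\T^3)$.
\end{lemma}

\begin{proof}
It suffices to prove \eqref{hol} for $\Gt$ and then periodise. Let $t'\le t$ and $s<t$, and put $\varrho=\|z-z'\|/\sqrt{t-s}$. If $\varrho\ge1/8$, then \eqref{hol} follows from \eqref{gauss}. Otherwise put $u=\varrho(t-s)$ and $r=t-u$. Then $t-t'\le\varrho u$ and $|x-x'|\le\sqrt{\varrho u}$. Moreover,
\[
\beta^x_{r,t}-\beta^{x'}_{r,t'}=O\bigl(|x-x'|^\alpha\sqrt u+\sqrt{t-t'}\bigr).
\]
Comparing the two Gaussians in \eqref{back}, we find
\[
\|\Gt(z;r,\cdot)-\Gt(z';r,\cdot)\|_1=O\bigl(u^{\alpha/4}+\varrho^{1/2}+|x-x'|^\alpha\bigr)=O(\varrho^{\alpha/4}).
\]
By (P1) and (P3), $\Gt(z;s,y)-\Gt(z';s,y)=O((t-s)^{-3/2}\varrho^{\alpha/4})$. The geometric mean of this bound and \eqref{gauss} is \eqref{hol}. By (P2), the corresponding H\"older estimate holds in $y$.

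Apply \eqref{energy} with $\sigma=\sigma^\eps$, $\sigma'=\sigma^{\eps'}$ and the same datum $f\in L^2(\R^3)$. By (P3),
\[
\|S^\eps_{t,s}f-S^{\eps'}_{t,s}f\|_2=O\bigl(\sup|\sigma^\eps-\sigma^{\eps'}|\,\|f\|_2\bigr).
\]
So local averages of $\Gt^\eps$ in $(x,y)$ are Cauchy. The uniform H\"older estimates then make $\Gt^\eps$, and hence $G^\eps$, Cauchy at each point. By \eqref{hol} and Kolmogorov's criterion, $G^\eps(\cdot\,;s,y)$ is Cauchy in $L^p(\Omega;C([t_1,t_2]\times\T^3))$, and it is bounded there uniformly in $y$. Integration in $y$ gives the last assertion.
\end{proof}

\section{Counterterms}\label{s3}

Let $H=L^2((-1,\infty)\times\T^3)$, and define $g_z\in H$ by $g_z(r,\cdot)=P_\eps G(z;r,\cdot)$. Given $w$, the field $X(z)$ is the Wiener integral of $g_z$. It is therefore conditionally Gaussian, with covariance $\Cv(z,z')=\la g_z,g_{z'}\ra_H$, and $A(z)=\Cv(z,z)$. By (P1) and (P3), $\|G(t,x;r,\cdot)\|_2\le C(t-r)^{-3/4}$. Consequently, pathwise,
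\begin{equation}\label{path}
0\le\Cv(z,z')\le C|t-t'|^{-1/2}.
\end{equation}

\begin{lemma}\label{cov}
The following hold at distinct points, also when the two factors have different cut-offs:
\begin{align}
\la g_{z_1},g_{z_2}\ra&=\Os(\|z_1-z_2\|^{-1}),\label{cov1}\\
\la g_{z_1}-g_{z_1'},g_{z_2}-g_{z_2'}\ra
&=\Os\Bigl(\|z_1-z_1'\|^\delta\|z_2-z_2'\|^\delta\sum_{\zeta_i\in\{z_i,z_i'\}}\|\zeta_1-\zeta_2\|^{-1-2\delta}\Bigr).\label{cov2}
\end{align}
Moreover, $X^\eps$ is Cauchy in $L^p(\Omega;C([0,T];C^{-\nu}))$ for all $\nu>1/2$ and $p<\infty$.
\end{lemma}

\begin{proof}
Insert \eqref{gauss} or \eqref{hol} and integrate in space. Uniformly in the cut-offs,
\[
(P_\eps\Gb_{u_1}*P_{\eps'}\Gb_{u_2})(x)\le C(\sqrt{u_1}+\sqrt{u_2}+|x|)^{-3}.
\]
Let $u$ be the smaller of the two time lags. The remaining time integral is bounded by a sum of terms
\[
C\int_0^\infty u^{-\delta'}(\sqrt u+\|\zeta_1-\zeta_2\|)^{-3}\vd u=C'\|\zeta_1-\zeta_2\|^{-1-2\delta'},
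\]
with $\delta'=0$ for \eqref{cov1} and $\delta'=\delta$ for \eqref{cov2}. Convergence follows from Lemma \ref{holder}.

Now test $X$ against a bump function $\varphi^\lambda$ of mass one and width $\lambda$. By conditional Gaussianity and interpolation,
\[
\la X(t),\varphi^\lambda\ra=\Os(\lambda^{-1/2}),\qquad
\la X(t)-X(t'),\varphi^\lambda\ra=O(|t-t'|^{\delta'/2}\lambda^{-1/2-\delta'})
\]
for $0<\delta'\le\delta$. Besov embedding and Kolmogorov's criterion finish the proof.
\end{proof}

For $z=(t,x)\in[0,T]\times\T^3$, define
\[
Q(z,z')=2G(z;z')\Cv(z,z')^2,\qquad B(z)=\int_{t-1<t'<t}Q(z,z')\vd z'.
\]
For fixed $\eps$, both $A$ and $B$ are bounded.

\begin{lemma}\label{counter}
We have $B(z)-b_\eps=\Os(1)$. If $\alpha>1/2$, then also $A(z)-a_\eps=\Os(1)$. Thus in both cases of Theorem \ref{main},
\[
V:=m_\eps-3A+9B=\Os(1).
\]
\end{lemma}

\begin{proof}
Unfolding the periodisation gives
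\[
A(z)=\int_0^{t+1}\sum_{n\in\Z^3}\bigl\la P_\eps\Gt(z;t-u,\cdot),P_\eps\Gt(z;t-u,\cdot+n)\bigr\ra\vd u,
\qquad a_\eps=\int_0^\infty\|\Gamma_{u+\eps^2}\|_2^2\vd u .
\]
The terms with $n\ne0$ sum to $O(1)$ by \eqref{gauss}. If $\alpha>1/2$, choose $\gamma\in(1/4,\alpha/2)$. By (P2) and \eqref{second}, the term with $n=0$ differs from $\|\Gamma_{u+\eps^2}\|_2^2$ by $O(u^{2\gamma-3/2})$, which is integrable at zero. The integrands converge for each $u$, and so does the part of $a_\eps$ with $u>t+1$. This proves the assertion about $A$.

For $B$, fix $0<r<1$. Let $z'=(t-r,x')$ with $x'\in\R^3$, and put $\beta=\beta^x_{t-r,t}$. We claim that
\begin{equation}\label{covfreeze}
\Cv(z,z')-c_\eps(r,x-x'-\beta)=O\bigl(r^{-1/2}(r^{\alpha/4}+|x-x'|^\alpha+|x-x'|)\bigr).
\end{equation}
Unfold $\Cv$ as above, with source time $t-r-u$. The terms with $n\ne0$ contribute $O(1)$ if $|x-x'|\le1/2$, and $O(r^{-1/2})$ in any case.

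In the term with $n=0$, replace the two kernels by
\[
\Gamma_{r+u}(x-\beta^x_{t-r-u,t}-\cdot)\quad\text{and}\quad\Gamma_u(x'-\beta^x_{t-r-u,t-r}-\cdot).
\]
By \eqref{back} and \eqref{hyp}, the errors in $L^2$ are $O((r+u)^{\alpha/4-3/4})$ and $O(u^{-3/4}(u^{\alpha/4}+|x-x'|^\alpha))$, respectively. The kernels themselves have $L^2$ norms at most $C(r+u)^{-3/4}$ and $Cu^{-3/4}$. After integration in $u$, the resulting error is within the bound \eqref{covfreeze}. The pairing of the two mollified Gaussians is exactly $\Gamma_{r+2u+2\eps^2}(x-x'-\beta)$. Its integral over $u>t-r+1$ is bounded. This proves \eqref{covfreeze}.

Both $\Cv$ and $c_\eps$ are at most $Cr^{-1/2}$. Using \eqref{back} and \eqref{covfreeze}, and then shifting $x'$ by $\beta$, we obtain
\[
\int_{\R^3}\Gt(z;z')\Cv(z,z')^2\vd x'-\int_{\R^3}\Gamma_r(y)c_\eps(r,y)^2\vd y=O(r^{\alpha/4-1}).
\]
The left side converges for each $r$. Integration over $0<r<1$ gives $B-b_\eps=\Os(1)$.
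\end{proof}

\section{Stochastic estimates}\label{s4}

Let $X_2=X^2-A$ and $X_3=X^3-3AX$ be the conditional Wick powers, and put $X_1=X$ and $X_0=1$. On an interval $J=[s,t]$, write $I[h](r)=\int_s^rS_{r,r'}h(r')\vd r'$. The remainder $\psi=\phi^\eps-X^\eps$ satisfies, with $\lambda=1$,
\begin{equation}\label{mild}
\psi(r)=S_{r,s}\psi(s)+I\Bigl[\sum_{j=1}^4\lambda^jF_j(\psi)\Bigr](r),
\end{equation}
where
\[
F_1=-X_3,\quad F_2=-3X_2\psi,\quad F_3=-3X\psi^2+(V-9B)X,\quad F_4=-\psi^3+(V-9B)\psi .
\]
Let $\Phi^j_J(f)$ be the coefficient of $\lambda^j$ in $\psi(t)$ when $\psi(s)=f$. Put $\bar f(r)=S_{r,s}f$ and $Y=I[X_3]$. Then $\Phi^0_J=S_J:=S_{t,s}$, and, evaluating at time $t$,
\begin{equation}\label{trees}
\begin{aligned}
\Phi^1_J(f)&=-I[X_3],\qquad \Phi^2_J(f)=-3I[X_2\bar f],\\
\Phi^3_J(f)&=I\bigl[3(X_2Y-3BX)-3X\bar f^2+VX\bigr],\\
\Phi^4_J(f)&=I\bigl[9(X_2I[X_2\bar f]-B\bar f)+6XY\bar f+V\bar f-\bar f^3\bigr].
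\end{aligned}
\end{equation}
These are polynomial maps on the complex Banach space $E=C(\T^3;\mathbf C)$. We write $\|\cdot\|$ for the norm of $E$ and $E_M$ for its closed ball of radius $M$. For a polynomial map $P$, put $|P|=\sup_{E_1}\|P(f)\|$. Since the degrees are bounded, $|P|$ controls the symmetric multilinear maps associated with the homogeneous parts of $P$.

From now on $J$ is a dyadic interval $[i2^{-n},(i+1)2^{-n}]\subset[0,T]$ with $n\ge0$. Its length is $\tau$, and its left and right halves are $J'$ and $J''$. The flow property of \eqref{mild} gives
\begin{equation}\label{chen}
\sum_{j=0}^4\lambda^j\Phi^j_J=\Bigl(\sum_{j=0}^4\lambda^j\Phi^j_{J''}\Bigr)\circ\Bigl(\sum_{j=0}^4\lambda^j\Phi^j_{J'}\Bigr)\pmod{\lambda^5}.
\end{equation}

\begin{lemma}\label{stoch}
For $1\le j\le4$ and every $\kappa>0$, we have $\Phi^j_J=\Os(\tau^{j/4-\kappa})$ in the norm $|\cdot|$.
\end{lemma}

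\begin{proof}
Put $\ell=\sqrt\tau$, and write $z=(r,x)$ and $z'=(r',x')$. The value of the arbitrarily small number $\kappa$ may change. Divide $\T^3$ into equal cubes $D$ with centres $x_D$ and side comparable to $\ell$. We first estimate integrals over a single box $J\times D$.

\begin{claim}\label{box}
Let $k$ and $h$ be $w$-measurable fields. Suppose that, for $z\in J\times D$ and $z'\in J\times\T^3$,
\[
k(z)=\Os(1),\quad h(z')=\Os(e^{|x'-x_D|/\ell}),\quad
h(z')-h(z)=O\bigl((\|z-z'\|/\ell)^\delta e^{|x'-x_D|/\ell}\bigr).
\]
Then $\int_{J\times D}kZ\vd z=\Os(\ell^{3+j/2-\kappa})$ for the following pairs:
\[
\begin{array}{c|c|c|c|c}
j&1&2&3&4\\ \hline
Z&X_3&X_2&X,\ \ X_2Y-3BX&1,\ \ XY,\ \ X_2I[X_2h]-Bh
\end{array}
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{box}]
Given $w$, the field $Z(z)$ is a finite sum of multiple Wiener integrals with $w$-measurable kernels $\zeta_z\in H^{\otimes n}$. Such an integral has $L^p$ norm at most $C_{n,p}$ times the norm of its kernel, symmetrised or not \cite{Nu}. It therefore suffices to show, for each term, that
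\begin{equation}\label{crit}
\la\zeta^\eps_{z_1},\zeta^{\eps'}_{z_2}\ra=\Os(\rho(z_1,z_2)),\qquad
\iint_{(J\times D)^2}\rho\le C\ell^{6+j-\kappa}.
\end{equation}
Indeed, $\eps=\eps'$ gives the moment bound. Expanding the squared norm of $\int k^\eps\zeta^\eps-\int k^{\eps'}\zeta^{\eps'}$ gives the Cauchy property. We use repeatedly that $\iint_{(J\times D)^2}\|z_1-z_2\|^{-\gamma}\le C\ell^{10-\gamma}$ for $0\le\gamma<5$.

For $Z=X_n$ we have $\zeta_z=g_z^{\otimes n}$. By \eqref{cov1} we may take $\rho=\|z_1-z_2\|^{-n}$, and \eqref{crit} holds with $j=4-n$.

The other products are $X_nI[X_{n'}h]$ with $(n,n')=(2,3),(1,3),(2,2)$, where $h=1$ in the first two cases. By the product formula, the term with $i$ contractions has kernel
\begin{equation}\label{prod}
\zeta_z=i!\binom ni\binom{n'}i\int_{s<r'<r}G(z;z')\Cv(z,z')^ih(z')\,g_z^{\otimes(n-i)}\otimes g_{z'}^{\otimes(n'-i)}\vd z'.
\end{equation}
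Since $r-r'\le\ell^2$, the Gaussian bound gives $G(z;z')=\Os(\|z-z'\|^{-3}e^{-2\|z-z'\|/\ell})$. Put $N_a(z)=\|z\|^{a-5}e^{-\|z\|/\ell}$. For $0<\theta\le a$ we have $N_a\le C\ell^{a-\theta}\|\cdot\|^{\theta-5}$. The usual convolution bound for powers of the parabolic distance then gives, for $\theta<\gamma<5$,
\begin{equation}\label{riesz}
\int N_a\le C\ell^a,\qquad
\int N_a(z-z')\|z'-z''\|^{-\gamma}\vd z'\le C\ell^{a-\theta}\|z-z''\|^{\theta-\gamma}.
\end{equation}

If $i\le1$, the scalar factor in \eqref{prod} is $\Os(N_{2-i}(z-z'))$, and $n'-i\ge1$. Apply \eqref{cov1}, and then \eqref{riesz} twice with $\theta=1/4$. This gives
\[
\rho=\ell^{7/2-2i}\|z_1-z_2\|^{1/2+2i-n-n'}.
\]
The singularity has order at most $9/2$, so $\iint\rho\le C\ell^{14-n-n'}$. This is \eqref{crit}.

If $i=2$, we combine \eqref{prod} with the counterterm. Put $\hat B(z)=\int_{r-1<r'<s}Q(z,z')\vd z'$. By \eqref{path}, $\int Q(z,z')\vd x'\le C/(r-r')$, so $\hat B(z)=\Os((r-s)^{-\kappa})$. For $(n,n')=(2,3)$ and $(2,2)$, the combined kernels are, respectively,
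\begin{gather*}
3\int_{s<r'<r}Q(z,z')(g_{z'}-g_z)\vd z'-3\hat B(z)g_z,\\
\int_{s<r'<r}Q(z,z')(h(z')-h(z))\vd z'-\hat B(z)h(z).
\end{gather*}
In these integrals $Q(z,z')=\Os(\|z-z'\|^{-5}e^{-2\|z-z'\|/\ell})$. For the first integral, \eqref{cov2} and \eqref{riesz} with $a=\theta=\delta$ give
\[
\rho=\sum_{l=0}^2\ell^{l\delta}\|z_1-z_2\|^{-1-l\delta},\qquad\iint\rho\le C\ell^9 .
\]
For $\hat Bg_z$, take $\rho=(r_1-s)^{-\kappa}(r_2-s)^{-\kappa}|x_1-x_2|^{-1}$, whose integral is at most $C\ell^{9-4\kappa}$. The second integral is $\Os(\ell^{-\delta}\int N_\delta)=\Os(1)$, and $\hat Bh=\Os((r-s)^{-\kappa})$. Thus \eqref{crit} holds in every case.
\end{proof}

\begin{claim}\label{smooth}
$S_{t+\tau,t}\circ\Phi^j_J\circ S_{s,s-\tau}=\Os(\tau^{j/4-\kappa})$.
\end{claim}

\begin{proof}[Proof of Claim \ref{smooth}]
Let $U=S_{t+\tau/2,t}\circ\Phi^j_J\circ S_{s,s-\tau}$. By \eqref{trees}, $U(f)(x_0)$ is a finite sum of terms
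\[
\int u(x_0;y_1,\dots,y_m)f(y_1)\cdots f(y_m)\vd y,\qquad 0\le m\le3 .
\]
The kernel $u$ is obtained by replacing each $\bar f$ with $G(\cdot\,;s-\tau,y_i)$, and integrating over $J\times\T^3$ against $G(t+\tau/2,x_0;\cdot)$. All these factors have time lag comparable to $\tau$.

Put $\varpi(x)=\ell^{-3}(1+|x|/\ell)^{-4}$. On $J\times D$ the factors just listed are $\Os(\varpi(x_D-y_i))$ and $\Os(\varpi(x_0-x_D))$. By Lemma \ref{holder}, the field $h=G(\cdot\,;s-\tau,y)/\varpi(x_D-y)$ satisfies the hypotheses of Claim \ref{box}. A factor $V$ can be included in $k$, by Lemma \ref{counter}. Therefore
\[
u(x_0;y)=\Os\Bigl(\ell^{3+j/2-\kappa}\sum_D\varpi(x_0-x_D)\prod_{i=1}^m\varpi(x_D-y_i)\Bigr).
\]
Since $\int\varpi\le C$ and $\sum_D\ell^3\varpi(x_0-x_D)\le C$, we get $u(x_0;\cdot)=\Os(\ell^{j/2-\kappa})$ in $L^1(\md y)$, uniformly in $x_0$. By Minkowski's inequality, $U=\Os(\ell^{j/2-\kappa})$ as a polynomial map from $E$ to $L^q(\T^3)$, for each $q<\infty$. Finally, $S_{t+\tau,t+\tau/2}=\Os(\tau^{-3/(2q)})$ as an operator from $L^q$ to $E$, by (P3) and Lemma \ref{holder}. Take $q$ large.
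\end{proof}

We remove the two smoothing operators by induction on $j$. The coefficient of $\lambda^j$ in \eqref{chen} reads
\begin{equation}\label{rec}
\Phi^j_J=S_{J''}\Phi^j_{J'}+\Phi^j_{J''}S_{J'}+R_J,
\end{equation}
where juxtaposition denotes composition. Here $R_J=0$ if $j=1$. In general, $R_J$ is a finite sum of multilinear compositions of maps $\Phi^i$ with $i<j$, whose indices add up to $j$. By induction, $R_J=\Os(\tau^{j/4-\kappa})$. Also, every $S_{r,r'}$ is $\Os(1)$ on $E$.

Let $J_0=J$ and $J_{i+1}=J_i''$, and let $s_i$ be the left endpoint of $J_i$. For fixed $\eps$, we have $|\Phi^j_{J_i}|\to0$ almost surely. Iterating \eqref{rec} gives
\[
\Phi^j_JS_{s,s-\tau}=\sum_{i\ge0}\bigl(S_{J_i''}\Phi^j_{J_i'}+R_{J_i}\bigr)S_{s_i,s-\tau}.
\]
By Claim \ref{smooth} for $J_i'$, the $i$th summand is $\Os((2^{-i}\tau)^{j/4-\kappa})$. Hence $\Phi^j_JS_{s,s-\tau}=\Os(\tau^{j/4-\kappa})$.

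Now take instead $J_{i+1}=J_i'$, with right endpoints $t_i$. Then
\[
\Phi^j_J=\sum_{i\ge0}S_{t,t_i}\bigl(\Phi^j_{J_i''}S_{J_i'}+R_{J_i}\bigr).
\]
The bound just proved applies to each summand, and the lemma follows.
\end{proof}

\section{Global estimates}\label{s5}

Define
\[
K=K_\eps=1+\max_{1\le j\le4}\ \sup_J\bigl(\tau^{-2j/9}|\Phi^j_J|\bigr)^{1/j}.
\]
There are $T2^n$ dyadic intervals of length $2^{-n}$, and $2/9<1/4$. We may therefore sum high moments in Lemma \ref{stoch} over $J$. It follows that $K=O(1)$, and that the family $(\Phi^j_J)_J$ is Cauchy in every $L^p(\Omega)$ for the norm $\sup_J\tau^{-2j/9}|\Phi^j_J|$.

The next argument is pathwise, and its constants are absolute. It remains valid if $K$ is replaced by a larger number. For $M\ge1$ put
\[
\vt=\vt(\tau,M)=\tau^{1/4}M^{1/2}+K\tau^{2/9}M^{1/3}.
\]
The maps $\Phi^1_J,\Phi^2_J,\Phi^3_J$ have degrees at most $0,1,2$. The map $\Phi^4_J+I[\bar f^3]$ is linear, and $\|I[\bar f^3]\|\le\tau\|f\|^3$. Thus
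\begin{equation}\label{size}
\|\Phi^j_J(f)\|\le CM\vt^j\quad\text{for }f\in E_{4M},
\end{equation}
and the associated multilinear maps obey the same bound on $E_{4M}$.

Let $\Phi_J=\sum_{j=0}^4\Phi^j_J$. Let $\Phi^{(n)}_J$ be the composition, in order of time, of these maps over the $2^n$ equal subintervals of $J$.

\begin{lemma}\label{sew}
There is $\vt_0>0$ such that the following hold whenever $\vt=\vt(\tau,M)\le\vt_0$. The maps $\Phi^{(n)}_J$ converge on $E_M$ to a map $\Psi_J$ with Lipschitz constant at most $1+C\vt$, and
\begin{equation}\label{sewn}
\|\Psi_J(f)-\Phi^{(n)}_J(f)\|\le CM\vt^52^{-n/10},\qquad n\ge0,\ f\in E_M .
\end{equation}
If $\|\psi(s)\|\le M$, then $\psi(t)=\Psi_J(\psi(s))$ and
\begin{equation}\label{between}
\|\psi(r)-S_{r,s}\psi(s)\|\le CM\vt\qquad\text{for all }r\in J .
\end{equation}
\end{lemma}

\begin{proof}
The operator $S_J$ is a contraction. By \eqref{size} and Cauchy's estimate, $\Phi_J$ has Lipschitz constant at most $1+C\vt$ on $E_{2M}$. Expand $\Phi_{J''}\circ\Phi_{J'}$ by multilinearity. By \eqref{chen}, the terms of total index at most $4$ add up to $\Phi_J$. Hence
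\begin{equation}\label{defect}
\|\Phi_{J''}(\Phi_{J'}(f))-\Phi_J(f)\|\le CM\vt^5,\qquad f\in E_M .
\end{equation}

We prove by induction on $n$ that $\|\Phi^{(n)}_J-\Phi_J\|\le LM\vt^5$ on $E_M$, simultaneously for all $J$ and $M$ with $\vt\le\vt_0$. We will arrange that $L\vt_0^4\le1$. The induction hypothesis then shows that $\Phi^{(n)}_{J'}$ maps $E_M$ into $E_{M'}$, where $M'=(1+C\vt)M$ and $C$ does not depend on $L$. For small $\vt_0$,
\[
\vt(\tau/2,M')\le2^{-2/9}(1+C\vt)\vt\le\vt_0 .
\]
In $\Phi^{(n+1)}_J=\Phi^{(n)}_{J''}\circ\Phi^{(n)}_{J'}$, replace the outer map by $\Phi_{J''}$ and then the inner map by $\Phi_{J'}$. With \eqref{defect}, this gives
\[
\|\Phi^{(n+1)}_J-\Phi_J\|\le\bigl(2^{-1/9}(1+C\vt_0)L+C\bigr)M\vt^5 .
\]
Choose $\vt_0$ so that $2^{-1/9}(1+C\vt_0)\le2^{-1/10}$. Then choose $L$ large, and finally decrease $\vt_0$ so that $L\vt_0^4\le1$. This closes the induction.

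After halving $\vt_0$, we have $\|\Phi^{(n)}_J-S_J\|\le CM\vt$ on $E_{2M}$. By Cauchy's estimate, every $\Phi^{(n)}_J$ has Lipschitz constant at most $1+C\vt$ on $E_M$. Let $d_n$ be the supremum of $\|\Phi^{(n+1)}_J(f)-\Phi^{(n)}_J(f)\|/(M\vt^5)$ over $f\in E_M$ and all pairs $J,M$ with $\vt\le\vt_0$. The same two replacements give $d_{n+1}\le2^{-1/9}(1+C\vt_0)d_n$. Decreasing $\vt_0$ if necessary, we obtain the limit $\Psi_J$ and \eqref{sewn}.

For fixed $\eps$, the coefficients of \eqref{mild} are bounded on $[0,T]\times\T^3$. By \eqref{trees}, $\Phi_J$ is then a one-step scheme for \eqref{mild} with local error of order $\tau^2$ on bounded sets. Gronwall's lemma gives $\Phi^{(n)}_J(\psi(s))\to\psi(t)$.

If $r\in J$ is dyadic, then $[s,r]$ is a union of consecutive dyadic intervals of distinct lengths. Sum the bounds $\|\Psi-S\|\le CM\vt$ over these intervals. The sum is geometric, and $\psi$ stays in $E_{2M}$ at the endpoints if $\vt_0$ is small. This proves \eqref{between} for dyadic $r$, and continuity gives it for all $r$.
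\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Let $f\in E_M$ be real, with $3\tau M^2\le1$. The function $y\mapsto y-\tau y^3$ is odd and increasing on $[-M,M]$. By (P1),
\[
\|S_Jf-I[\bar f^3](t)\|=\Bigl\|\frac1\tau\int_s^tS_{t,r}\bigl(\bar f(r)-\tau\bar f(r)^3\bigr)\vd r\Bigr\|\le M-\tau M^3 .
\]
If $\vt\le\vt_0$, we bound the other terms of \eqref{trees} by the definition of $K$ and use \eqref{sewn} with $n=0$. This yields
\[
\|\Psi_J(f)\|\le M\bigl(1-\tau M^2+C\vt^5+CK\tau^{2/9}M^{1/3}\bigr).
\]

Put $M_n=(\mu2^n)^{1/2}$, where $0<\mu\le1/3$. For $\tau=2^{-n}$ and $M_{n-1}\le M\le M_n$, we have
\[
\mu/2\le\tau M^2\le\mu,\qquad K\tau^{2/9}M^{1/3}\le K2^{-n/18},\qquad \vt\le\mu^{1/4}+K2^{-n/18}.
\]
Fix $\mu$ small and absolute. Then there is $n_1$, with $2^{n_1}\le CK^{18}$, such that for all $n\ge n_1$ we have $M_{n-1}\ge1$, $\vt\le\vt_0$ and $\|\Psi_J(f)\|\le(1-\mu/4)M$. So there is an absolute integer $L$ with the following property: $L$ consecutive steps of length $2^{-n}$ carry the real functions in $E_{M_n}$ into $E_{M_{n-1}}$.

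We claim that, for $n\ge n_1$,
\[
\|\psi(t)\|\le M_n\quad\text{whenever }t\in2^{-n}\Z\text{ and }L2^{-n}\le t\le T .
\]
This holds for large $n$, because $\psi$ is bounded for fixed $\eps$. If it holds for some $n>n_1$, we start at time $t-L2^{-n}$ and obtain it for $n-1$. This proves the claim.

By \eqref{between}, $\|\psi(t)\|\le CM_n$ for all $t\in[(L+1)2^{-n},T]$. Given $t$, take the least $n\ge n_1$ for which $t$ lies in this interval. Then $M_n\le C(t^{-1/2}+K^9)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{cov} and Theorem \ref{apriori}, it suffices to show that $\psi^\eps$ is Cauchy in probability in $C([t_0,T];E)$.

Put $\bar\psi(t)=S_{t,0}(\phi_0-X(0))$. The field $S_{t/2,0}X(0)$ is the Wiener integral of the restriction of $g_{(t/2,x)}$ to negative times. By (P3) and Lemma \ref{holder}, it is $\Os(t^{-1/4})$ at each point, and hence in every $L^q(\T^3)$ with $q<\infty$. Applying $S_{t,t/2}$ gives $\bar\psi(t)=\Os(t^{-1/4-\kappa})$ in $E$. Put $t_n=2^{-n}$. The following data are now known to be Cauchy in probability:
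\begin{enumerate}
\item[(a)] the families $(\Phi^j_J)_J$, in the weighted norms above;
\item[(b)] the sequence $(\bar\psi(t_n))_n$, in the norm $\sup_nt_n^{3/10}\|\bar\psi(t_n)\|$;
\item[(c)] for each $n$ and each $s\in t_n\Z$, the operators $S_{t,s}$, uniformly in $t\in[s+t_n,s+2t_n]$.
\end{enumerate}

By passing to subsequences, it is enough to consider a sequence $\eps\to0$ along which these data are almost surely Cauchy. Fix such an outcome. Replace $K$ by its supremum along the sequence, and let $K_0\ge1$ bound the norms in (b). Constants may now depend on $K$ and $K_0$. By \eqref{sewn}, $\Psi^\eps_J$ is Cauchy uniformly on $E_M$ whenever $\vt(\tau,M)\le\vt_0$.

\begin{claim}\label{layer}
For every sufficiently large $n$, the sequence $\psi^\eps(t_n)$ is Cauchy in $E$.
\end{claim}

\begin{proof}[Proof of Claim \ref{layer}]
On $J_n=[t_{n+1},t_n]$ take $M=2K_0t_{n+1}^{-3/10}$. Then $\vt\le Ct_n^{1/10}$, which is at most $\vt_0$ when $n$ exceeds some $n_0$ independent of $\eps$. With $\tau=t_{n+1}$, we have on $E_M$
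\[
\|\Psi_{J_n}-S_{J_n}\|\le C\bigl(\tau^{2/9}+\tau^{4/9}M+\tau^{2/3}M^2+\tau M^3+M\vt^5\bigr)\le Ct_n^{1/15}.
\]
For fixed $\eps$, the difference $\psi(t)-\bar\psi(t)$ tends to zero as $t\to0$. Increase $n_0$ so that the last bounds sum to at most $1/2$ over $n\ge n_0$. Induction forward in time, starting from an arbitrarily small $t_n$, shows that $\psi(t_{n+1})\in E_M$ at each step and that
\[
\|\psi^\eps(t_n)-\bar\psi^\eps(t_n)\|\le Ct_n^{1/15},\qquad n\ge n_0 .
\]
The Lipschitz constants $1+Ct_i^{1/10}$ of the maps $\Psi^\eps_{J_i}$ have a bounded product. Each of these maps is Cauchy in $\eps$. Thus, for $N>n\ge n_0$, (b) gives
\[
\limsup_{\eps,\eps'\to0}\|\psi^\eps(t_n)-\psi^{\eps'}(t_n)\|
\le C\limsup_{\eps,\eps'\to0}\|\psi^\eps(t_N)-\psi^{\eps'}(t_N)\|\le Ct_N^{1/15}.
\]
Let $N\to\infty$.
\end{proof}

By Theorem \ref{apriori}, $\psi^\eps$ is bounded on each interval $[t_n,T]$, uniformly in $\eps$. Divide this interval into finitely many dyadic intervals with $\vt\le\vt_0$. Claim \ref{layer} and Lemma \ref{sew} then show that $\psi^\eps(s)$ is Cauchy at every dyadic time $s\in(0,T]$.

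For $t\in[t_0,T]$ and large $n$, choose $s\in t_n\Z$ with $t\in[s+t_n,s+2t_n]$. Two applications of \eqref{between} give
\[
\|\psi^\eps(t)-S^\eps_{t,s}\psi^\eps(s)\|\le Ct_n^{2/9},
\]
with $C$ independent of $t$, $n$ and $\eps$. For fixed $n$ there are finitely many such $s$. By (c), the functions $S^\eps_{t,s}\psi^\eps(s)$ are Cauchy uniformly in $t$. Letting $n\to\infty$ proves that $\psi^\eps$ is Cauchy in $C([t_0,T];E)$.

Finally, no continuity of $\sigma^\eps$ in $\eps$ was assumed. Alternating between two admissible families along a sequence $\eps\to0$ gives another admissible family, so the two limits agree.
\end{proof}

\end{document}
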